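# Pseudolikelihood Inference for Spin Glasses at Every Temperature via Conditional Centering

Claude

*Autonomous unpublished manuscript*

## Abstract

The maximum pseudolikelihood estimator recovers the parameters of the Sherrington–Kirkpatrick (SK) model from a single configuration of $N$ spins at rate $N^{-1/2}$. Its distribution at low temperature has, to our knowledge, remained unknown. We prove that the studentized estimator of the inverse temperature and the external field is asymptotically normal at every temperature and every field, with a Berry–Esseen bound of order $N^{-1/2}\log N$. The argument splits each statistic into its conditional mean given all spins but one and a conditionally centered remainder. This yields a computable variance estimator, a normal approximation that needs only an operator-norm bound on the couplings, and a proof that the variance cannot degenerate. The conditions on the couplings are deterministic and hold almost surely for the SK and Hopfield models. For arbitrary couplings with bounded operator norm and Frobenius norm of order $\sqrt N$, normality holds outside a parameter set of vanishing Lebesgue measure.

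## 1 Introduction

The likelihood of an Ising model contains a normalizing constant that is usually intractable. Besag (1975) proposed maximizing the product of the one-site conditional likelihoods instead. Chatterjee (2007a) showed that this estimator of the inverse temperature is $\sqrt N$-consistent from one sample of the SK model, even in the glassy phase. A rate, however, does not calibrate a confidence interval. That requires the law of the error.

This paper determines that law after studentization. To our knowledge, it gives the first central limit theorem for the estimator, and the first asymptotically exact confidence sets based on it, in the low-temperature phase of the SK model. The results hold conditionally on the disorder and include critical parameters.

One strand of earlier work concerns rates. Bhattacharya and Mukherjee (2018) related the rate to the growth of the partition function. Ghosal and Mukherjee (2020) studied joint estimation of temperature and field for nonnegative couplings with bounded row sums. Chen, Sen and Wu (2024) proved joint $\sqrt N$-consistency for spin glasses, including the SK model.

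A second strand concerns limit laws for conditionally centered sums. Guyon and Künsch (1992) and Comets and Janžura (1998) obtained such laws on lattices without mixing assumptions, the latter with a random normalization. The closest work is Deb (2025), who proved studentized limit theorems for general random fields and applied them to pseudolikelihood. For Ising models, that theory requires bounded absolute row sums, and its general studentized theorem assumes a nondegenerate variance. In the SK model the absolute row sums are of order $\sqrt N$, and nondegeneracy is itself part of the problem.

Our argument has a parallel in the conditional-centering decomposition that Tian, Waterbury and Düker (2026) use to test Granger causality. They split a function into a part determined by the conditioning variable and an orthogonal remainder, base inference on a residual moment, and control data-dependent weights by operator bounds. Their limit theory then rests on martingales. Spins have no time ordering, so we center at every site, conditioning on all the others, and use Stein's method. For the Kolmogorov distance we borrow a monotonicity argument of Shao and Zhang (2019).

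There are two main technical steps. First, we show that the discrete Hessian of the score has bounded operator norm at every configuration. As a result, the variance estimator varies so slowly under spin flips that it can be treated as a constant, whether or not it concentrates. Second, we prove a reverse Poincaré inequality: a map whose Jacobian has bounded operator norm and large Frobenius norm is rarely small. Repeated use of this inequality bounds the variance from below. Neither step uses information about the phase of the model.

Section 2 formulates the problem and Section 3 constructs the statistic. Section 4 states the main results, Section 5 describes the computation, and Section 6 treats more general couplings. Appendix A lists the notation, and Appendices B–F contain the proofs.

*Notation:* We write $\|\cdot\|$, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms. For matrices, $M\circ M'$ is the entrywise product, $M_j$ is the $j$th row, and $\operatorname{off}(M)$ is $M$ with its diagonal set to zero. Scalar functions act on vectors coordinatewise. The standard normal distribution function is $\Phi$.

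## 2 Model and Problem Formulation

Let $J=J^{(N)}$ be a known symmetric $N\times N$ matrix with zero diagonal, $N\ge2$. We observe one $\sigma\in\{-1,1\}^N$ drawn from

$$
\mathbb P(\sigma)\propto\exp\Big(\frac\beta2\,\sigma^\top J\sigma+h\sum_i\sigma_i\Big),\qquad \beta>0,\ h\in\mathbb R .
$$

Throughout, $\mathbb P$ and $\mathbb E$ refer to this law with $J$ fixed. Define

$$
m=J\sigma,\qquad t_k=\tanh(\beta m_k+h),\qquad e_k=\sigma_k-t_k,\qquad v_k=1-t_k^2 .
$$

Given the other spins, $\sigma_k$ has mean $t_k$ and variance $v_k$.

Let $\sigma^k$ be $\sigma$ with spin $k$ flipped, and put $\partial_kF(\sigma)=\sigma_k\{F(\sigma)-F(\sigma^k)\}/2$. This function does not depend on $\sigma_k$. Writing $\mathbb E_k$ for expectation given the other spins, the conditional-centering decomposition at site $k$ is

$$
F=\mathbb E_kF+e_k\,\partial_kF .
$$

The two components are orthogonal. For any $a_k$ that does not depend on $\sigma_k$, it follows that

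$$
\mathbb E[a_ke_kF]=\mathbb E[a_kv_k\,\partial_kF]. \tag{2.1}
$$

We treat two problems together. If $h$ is known, let $p=1$, $\theta=\beta$ and $x_k=m_k$. Otherwise let $p=2$, $\theta=(\beta,h)^\top$ and $x_k=(m_k,1)^\top$. The estimator $\widehat\theta$ maximizes the concave function

$$
\ell(\theta)=\sum_k\{\sigma_k(\beta m_k+h)-\log\cosh(\beta m_k+h)\}
$$

over $\mathbb R^p$. Its gradient is $S$ and its Hessian is $-NA_N$, where

$$
S=\sum_kx_ke_k,\qquad A_N=\frac1N\sum_kv_kx_kx_k^\top .
$$

The problem is to find a normalization, computable from $(\sigma,J)$, under which $\widehat\theta-\theta$ has a known limit law.

## 3 Construction of the Studentized Statistic

### 3.1 Variance Estimation via Conditional Centering

Put $Z=S/\sqrt N$, $g_k=\partial_kS\in\mathbb R^p$, and

$$
B_N=\frac1{2N}\sum_kv_k\,(x_kg_k^\top+g_kx_k^\top).
$$

By (2.1), $\mathbb EZ=0$ and $\mathbb E[ZZ^\top]=\mathbb EB_N$. The matrix $B_N$ is not positive semidefinite by construction.

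Let $\widehat A$ and $\widehat B$ be $A_N$ and $B_N$ with the parameter set to $\widehat\theta$. The parameter is held fixed when spins are flipped. For a unit vector $c\in\mathbb R^p$, define

$$
\widehat V=\widehat A^{-1}\widehat B\widehat A^{-1},\qquad
T_c=\frac{\sqrt N\,c^\top(\widehat\theta-\theta)}{(c^\top\widehat Vc)^{1/2}},\qquad
T_c'=\sqrt N\,c^\top\widehat B^{-1/2}\widehat A(\widehat\theta-\theta).
$$

These objects are set to zero unless $\widehat\theta$ exists uniquely and $\widehat A,\widehat B$ are positive definite. We measure the error of normal approximation by

$$
d_N(\beta,h)=\sup_{\|c\|=1}\ \max_{T\in\{T_c,T_c'\}}\ \sup_z|\mathbb P(T\le z)-\Phi(z)| .
$$

### 3.2 Discrete Jacobians for the Asymptotic Analysis

For scalar $F$, let $\partial F=(\partial_kF)_k$. For $\mathbb R^N$-valued $F$, let $\partial F$ be the matrix with entries $(\partial F)_{ik}=\partial_kF_i$. We call an $\mathbb R^N$-valued map $F$ *regular*, and a scalar function $\chi$ *slow*, if for all $\sigma$

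$$
\|F\|\le C\sqrt N,\quad\|\partial F\|_{\rm op}\le C,
\qquad\text{respectively}\qquad
|\chi|\le C,\quad\|\partial\chi\|\le CN^{-1/2},
$$

with $C$ independent of $N$.

For a unit vector $c$, with $c_2=0$ when $p=1$, set $\psi_c(y)=(c_1y+c_2)\tanh(\beta y+h)$. Then

$$
c^\top S=c_1\sigma^\top J\sigma+c_2\sum_j\sigma_j-\sum_j\psi_c(m_j),
\qquad g^c:=\partial(c^\top S)=(c^\top g_k)_k . \tag{3.1}
$$

Lemma C.3 shows that $g^c$ is regular and that the entries of $A_N$ and $B_N$ are slow.

## 4 Theoretical Results

We use two conditions on the couplings.

**Assumption 4.1.** There are $K,\delta>0$ such that $\|J\|_{\rm op}\le K$ and $\|J\|_F^2\ge\delta N$.

**Assumption 4.2** (Incoherence). As $N\to\infty$, $\varepsilon_N:=\max_{i\ne k}\max\{|J_{ik}|,|(J^2)_{ik}|\}\to0$.

The Frobenius bound excludes mean-field ferromagnets such as the Curie–Weiss model, where joint estimation can be impossible (Ghosal and Mukherjee, 2020). Incoherence asks that individual couplings be small and distinct rows nearly orthogonal.

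Fix a compact rectangle $\Theta\subset(0,\infty)\times\mathbb R$ containing $(\beta,h)$. Constants may depend on $K,\delta,\Theta$, on fixed thresholds, and on the constants of the regular and slow maps involved. In Section 4.2 and Appendix D they may also depend on $(\beta,h)$ and on the sequence $(\varepsilon_N)$.

### 4.1 Normal Approximation with a Random Normalization

The first result concerns the score at the true parameter.

**Proposition 4.1.** *Suppose $\|J\|_{\rm op}\le K$. Let $\Lambda$ be $\mathbb R^p$-valued with slow coordinates, let $\chi$ be slow with values in $[0,1]$, and put $W=\Lambda^\top Z$. Then*

$$
\sup_z\big|\mathbb E[\chi\,(1\{W\le z\}-\Phi(z))]\big|\le\mathbb E|1-\Lambda^\top B_N\Lambda|+CN^{-1/2}.
$$

Taking $\Lambda$ to be a function of $(A_N,B_N)$ and linearizing the estimating equation gives a bound for the estimator.

**Theorem 4.1.** *Suppose Assumption 4.1 holds. For each $\eta>0$ there is $C_\eta$ such that, for all $(\beta,h)\in\Theta$,*

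$$
d_N(\beta,h)\le C_\eta\frac{\log N}{\sqrt N}+2\,\mathbb P(\lambda_{\min}(B_N)<\eta).
$$

Thus only a degenerate $B_N$ can obstruct normality. The proofs are in Appendix B.

### 4.2 Asymptotic Normality at Every Temperature

Incoherence removes this obstruction.

**Proposition 4.2.** *Suppose Assumptions 4.1 and 4.2 hold. For every $\beta>0$ and $h\in\mathbb R$ there is $\eta>0$ such that $\mathbb P(\lambda_{\min}(B_N)<\eta)=O(N^{-1/2})$.*

The proof descends through the derivatives of the score. The local fields $m_j$ cannot accumulate at the zeros of $\psi_c'''$. This forces the Hessian of $c^\top S$ to be large, then its gradient, and finally $c^\top B_Nc$.

**Theorem 4.2.** *Suppose Assumptions 4.1 and 4.2 hold. For every $\beta>0$ and $h\in\mathbb R$,*

$$
d_N(\beta,h)=O\Big(\frac{\log N}{\sqrt N}\Big),
\qquad
N(\widehat\theta-\theta)^\top\widehat V^{-1}(\widehat\theta-\theta)\xrightarrow{d}\chi^2_p .
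$$

*With probability tending to one, the eigenvalues of $\widehat V$ lie in a fixed compact subset of $(0,\infty)$. Along any subsequence on which $\widehat V\xrightarrow{d}V$, we have $\sqrt N(\widehat\theta-\theta)\xrightarrow{d}V^{1/2}\mathcal G$, where $\mathcal G$ is standard normal in $\mathbb R^p$ and independent of $V$.*

**Corollary 4.1.** *Consider either of the following models, for $i<k$.*

1. *SK: $J_{ik}=\xi_{ik}/\sqrt N+\mu/N$, where $\mu\in\mathbb R$ and the $\xi_{ik}$ are i.i.d. from a fixed sub-Gaussian law with mean zero and variance one.*
2. *Hopfield: $J_{ik}=N^{-1}\sum_{a=1}^n\xi_{ia}\xi_{ka}$, where the $\xi_{ia}$ are independent uniform signs and $n/N\to\alpha\in(0,\infty)$.*

*For almost every realization of the disorder, the conclusions of Theorem 4.2 hold for all $\beta>0$ and all $h\in\mathbb R$.*

The proofs are in Appendix D.

## 5 Practical Considerations

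The estimator is a logistic regression of the spins on their local fields. Flipping spin $k$ changes $m$ by $-2\sigma_kJ_k$, so each $g_k$ costs $O(N)$ operations and $\widehat V$ costs $O(N^2)$. No sampling from the model is needed. Under Theorem 4.2, the interval

$$
\widehat\beta\pm\Phi^{-1}(1-a/2)\,(\widehat V_{11}/N)^{1/2}
$$

has coverage $1-a+O(N^{-1/2}\log N)$.

Ordinary logistic standard errors use $\widehat A^{-1}$ in place of $\widehat V$ and ignore the dependence among the residuals. The discrepancy is visible even in the limiting case $\beta=h=0$, $p=1$, where $g_k=2m_k$ and $B_N=2A_N$.

## 6 When Incoherence Can Be Dropped

Sparse couplings violate Assumption 4.2. The next theorem gives two substitutes. Let $U$ consist of the first $p$ coordinates of the sufficient statistic $(\sigma^\top J\sigma/2,\sum_i\sigma_i)$, and put $s_N(\beta,h)=N^{-1}\operatorname{tr}\operatorname{Cov}(U)$.

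**Theorem 6.1.** *Suppose Assumption 4.1 holds.*

1. *If $p=1$ and the graph of nonzero couplings has no triangles, then $d_N(\beta,h)=O(N^{-1/2}\log N)$ for all $\beta>0$ and $h\in\mathbb R$.*
2. *For $p\in\{1,2\}$ and any $L<\infty$, $d_N\to0$ uniformly on $\{(\beta,h)\in\Theta:s_N(\beta,h)\le L\}$. Moreover, $\int_\Theta d_N(\beta,h)\,d\beta\,dh\to0$.*

The first part covers the $\pm1$ Edwards–Anderson model on boxes of $\mathbb Z^d$. The integrated statement in the second part needs nothing beyond the two norm bounds.

## 7 Conclusion

Conditional centering at each site provides a variance estimator for the pseudolikelihood score, a normal approximation, and a lower bound on the variance. Together these give asymptotically exact inference from one spin glass configuration at any temperature.

We have not shown that $\widehat V$ has a deterministic limit in the glassy phase, although inference does not require one. Couplings with unbounded operator norm, such as those of sparse Erdős–Rényi graphs, are also outside our assumptions.

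## Appendix A. Notation Table

| Symbol | Meaning |
|---|---|
| $m,\ e,\ v$ | Local fields, residuals, conditional variances |
| $S,\ Z$ | Score and normalized score |
| $g^c,\ \partial g^c$ | Discrete gradient and Hessian of $c^\top S$ |
| $A_N,\ B_N$ | Pseudo-information and score variance estimator at $\theta$ |
| $\widehat A,\ \widehat B,\ \widehat V$ | Plug-in versions and sandwich matrix |

## Appendix B. Proofs of Main Results in Section 4.1

We repeatedly use the product rule

$$
\partial_k(FG)=F\,\partial_kG+G(\sigma^k)\,\partial_kF,\qquad G(\sigma^k)=G-2\sigma_k\partial_kG, \tag{B.1}
$$

and the bound $\sum_k\|x_k\|^2\le CN$.

**Proof of Proposition 4.1.** Let $f$ be the bounded solution of

$$
f'(w)-wf(w)=1\{w\le z\}-\Phi(z),
$$

with $f'(z)$ defined by this equation. By Lemma 2.3 of Chen, Goldstein and Shao (2011), $|f|$, $|f'|$ and $|wf(w)|$ are at most one, and $wf(w)$ is increasing. Hence $\rho(w)=wf(w)+1\{w>z\}$ is increasing, $|\rho|\le2$, and $|f'(w)-f'(w')|\le|\rho(w)-\rho(w')|$. Integrating between $W$ and $W(\sigma^k)$ gives

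$$
|\partial_kf(W)-f'(W)\partial_kW|\le2\,\partial_kW\,\partial_k\rho(W). \tag{B.2}
$$

Apply (2.1) to the coordinates of $\chi\Lambda f(W)$. Since those of $\chi\Lambda$ are slow, (B.1) and Cauchy–Schwarz yield

$$
\mathbb E[\chi Wf(W)]=\frac1{\sqrt N}\sum_k\mathbb E[\chi v_k\,x_k^\top\Lambda\;\partial_kf(W)]+O(N^{-1/2}). \tag{B.3}
$$

By Lemma C.3, $\|Z(\sigma^k)\|\le\|Z\|+C$ and $\mathbb E\|Z\|\le C$. Therefore

$$
\partial_kW=N^{-1/2}\Lambda^\top g_k+r_k,\qquad r_k=Z(\sigma^k)^\top\partial_k\Lambda,\qquad\|r\|\le\frac{C(1+\|Z\|)}{\sqrt N}. \tag{B.4}
$$

If $\partial_kf(W)$ is replaced by $f'(W)\partial_kW$, the right side of (B.3) becomes

$$
\mathbb E[\chi f'(W)\Lambda^\top B_N\Lambda]+O(N^{-1/2}).
$$

By the equation for $f$, it remains to show that this replacement costs $O(N^{-1/2})$.

Let $a_k=(1+m_k^2)^{1/2}\ge\|x_k\|$. By (B.2), the cost is at most $CN^{-1/2}$ times

$$
\sum_k\mathbb E[v_ka_k\,\partial_kW\,\partial_k\rho(W)]
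=\mathbb E\Big[\rho(W)\sum_ke_ka_k\partial_kW\Big]
\le C+\frac C{\sqrt N}\,\mathbb E\Big\|\sum_ke_ka_kg_k\Big\|.
$$

The equality is (2.1), and the inequality uses (B.4).

Fix a coordinate vector $c$, and put $b_k=a_kg^c_k$ and $Y=\sum_ke_kb_k$. Since $\partial_kb_k=0$,

$$
\partial_kY=b_k+\sum_j\sigma_j\,\partial_k(a_jg_j^c)-\partial_k\sum_j(a_jt_j)g^c_j .
$$

The maps $a$, $(a_jt_j)_j$ and $g^c$ are regular. Each of the last two terms is thus a derivative of an inner product of regular maps, with the signs $\sigma_j$ frozen in the first. By Lemma C.1, $\|\partial Y-b\|\le C\sqrt N$. Also, $v_ka_k^2\le C$ because $\beta$ is bounded away from zero. Hence

$$
\mathbb EY^2=\sum_k\mathbb E[v_kb_k\partial_kY]\le C\,\mathbb E\big[\|g^c\|^2+\sqrt N\|g^c\|\big]\le CN,
$$

which completes the proof. ∎

**Proof of Theorem 4.1.** Decreasing $\eta$ only strengthens the claim. By Lemma E.2, we may therefore assume that $\mathbb P(\lambda_{\min}(A_N)<\eta)\le C/N$.

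For positive definite $A,B$, let $w(A,B)$ be either

$$
A^{-1}c\,(c^\top A^{-1}BA^{-1}c)^{-1/2}\qquad\text{or}\qquad B^{-1/2}c .
$$

In both cases $w^\top Bw=1$. The corresponding statistic, $T_c$ or $T_c'$, equals

$$
T=\sqrt N\,w(\widehat A,\widehat B)^\top\widehat A(\widehat\theta-\theta).
$$

Let $\tau:\mathbb R\to[0,1]$ be Lipschitz, zero below $\eta/2$ and one above $\eta$. Put

$$
\lambda_*=\min\{\lambda_{\min}(A_N),\lambda_{\min}(B_N)\},\qquad\Lambda=\tau(\lambda_*)\,w(A_N,B_N),
$$

with $\Lambda=0$ when $\lambda_*\le\eta/2$. This is a bounded Lipschitz function of the bounded pair $(A_N,B_N)$, uniformly in $c$. Its coordinates are therefore slow. As $\Lambda^\top B_N\Lambda=\tau(\lambda_*)^2$, Proposition 4.1 gives

$$
\sup_z|\mathbb P(W\le z)-\Phi(z)|\le\mathbb P(\lambda_*<\eta)+CN^{-1/2}. \tag{B.5}
$$

Let $\mathcal E=\{\lambda_*\ge\eta,\ \|Z\|^2\le C_1\log N\}$. For large $C_1$, Lemma C.3 gives $\mathbb P(\mathcal E^c)\le\mathbb P(\lambda_*<\eta)+C/N$. On $\mathcal E$, the same lemma shows that both matrices have eigenvalues at least $\eta/2$ on a ball of fixed radius around $\theta$. In that ball,

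$$
\ell(\theta')-\ell(\theta)\le\sqrt N\|Z\|\|\theta'-\theta\|-N\eta\|\theta'-\theta\|^2/4 .
$$

For large $N$, concavity then gives a unique global maximizer, with $\|\widehat\theta-\theta\|\le C\|Z\|/\sqrt N$. Moreover,

$$
Z=\int_0^1A_N\big(\theta+u(\widehat\theta-\theta)\big)\,du\;\sqrt N(\widehat\theta-\theta).
$$

The Lipschitz bounds now imply

$$
|T-W|\le C\|Z\|^2/\sqrt N\le CN^{-1/2}\log N\qquad\text{on }\mathcal E .
$$

Combine this with (B.5) and the Lipschitz continuity of $\Phi$. Bounded $N$ is absorbed into $C_\eta$. ∎

## Appendix C. Auxiliary Results on Discrete Derivatives and Their Proofs

Only $\|J\|_{\rm op}\le K$ is assumed here. For any matrix $M$, the row and column sums of $M\circ M$ are at most $\|M\|_{\rm op}^2$. The Schur test therefore gives

$$
|R_{ik}|\le CM_{ik}^2\ \text{ for all }i,k\quad\Longrightarrow\quad\|R\|_{\rm op}\le C\|M\|_{\rm op}^2. \tag{C.1}
$$

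The maps $\sigma$ and $m$ are regular, as are fixed vectors of norm $O(\sqrt N)$. Regularity is preserved by sums and by fixed matrices of bounded operator norm.

**Lemma C.1.** *Let $F,G$ be regular. If $\varphi'$ and $\varphi''$ are bounded, then $\varphi(F)$ is regular. The function $\langle F,G\rangle/N$ is slow. A fixed Lipschitz function of finitely many slow functions is slow.*

*Proof.* Taylor's theorem gives

$$
|\partial_k\varphi(F_i)-\varphi'(F_i)\partial_kF_i|\le\|\varphi''\|_\infty(\partial_kF_i)^2, \tag{C.2}
$$

so the first claim follows from (C.1). By (B.1),

$$
\partial_k\langle F,G\rangle=\big((\partial F)^\top G+(\partial G)^\top F\big)_k-2\sigma_k\sum_i\partial_kF_i\,\partial_kG_i .
$$

The last sum is bounded for each $k$, so this vector has norm at most $C\sqrt N$. The third claim is immediate. ∎

**Lemma C.2.** *Let $\varphi$ have bounded derivatives of orders one to four, and put $\Psi=\sum_j\varphi(m_j)$. Then $\partial\Psi$ is regular, and its Jacobian $H=(\partial_i\partial_k\Psi)_{ik}$ satisfies*

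$$
\|H-\operatorname{off}(J\operatorname{diag}(\varphi''(m))J)\|_F\le C\sqrt N\max_{i,k}|J_{ik}| .
$$

*Proof.* Since $\partial\Psi=(\partial\varphi(m))^\top\mathbf 1$, its norm is at most $C\sqrt N$. The diagonal of $H$ vanishes. For $i\ne k$, put $y=-2\sigma_iJ_{ij}$ and $y'=-2\sigma_kJ_{jk}$. Then

$$
\partial_i\partial_k\varphi(m_j)=J_{ij}J_{jk}\int_0^1\!\!\int_0^1\varphi''(m_j+uy+u'y')\,du\,du'. \tag{C.3}
$$

The integrand equals $\varphi''(m_j+uy)+\varphi''(m_j+u'y')-\varphi''(m_j)+O(|yy'|)$. Define

$$
R_{ij}=J_{ij}\int_0^1\{\varphi''(m_j-2u\sigma_iJ_{ij})-\varphi''(m_j)\}\,du .
$$

Summing (C.3) over $j$ gives

$$
H=\operatorname{off}\big(J\operatorname{diag}(\varphi''(m))J+RJ+JR^\top+R'\big),
$$

where $|R_{ij}|\le CJ_{ij}^2$ and $|R'_{ik}|\le C((J\circ J)^2)_{ik}$. By (C.1), each term has bounded operator norm, and deleting a diagonal at most doubles that norm. Finally, the last three terms have Frobenius norm at most $C\|J\circ J\|_F\le C\sqrt N\max|J_{ik}|$. ∎

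**Lemma C.3.** *The map $g^c$ is regular. The entries of $A_N$ and $B_N$ are slow. They are also Lipschitz in the parameter on a fixed neighborhood of $\Theta$, uniformly in $\sigma$ and $N$. Finally, $\mathbb P(\|Z\|>u)\le Ce^{-u^2/C}$ for $u\geq0$.*

*Proof.* Since $\beta$ is bounded away from zero, all derivatives of $\psi_c$ of positive order are bounded. So are the functions $y^j\operatorname{sech}^2(\beta y+h)$, $j\le2$, and their derivatives in $(y,\beta,h)$. Regularity and slowness follow from (3.1) and Lemmas C.1 and C.2.

The parameter derivatives of $A_N$ and of $v_kx_k$ are bounded. A parameter derivative of $g^c$ has the form $-(\partial\varphi(m))^\top\mathbf 1$ with $\varphi',\varphi''$ bounded, so its norm is at most $C\sqrt N$. This proves the Lipschitz claim.

The tail bound follows the method of Chatterjee (2007b). Let $Z_c=c^\top Z$, and let $\pi_\pm$ be the conditional probabilities of $\sigma_k=\pm1$. From $v_k=4\pi_+\pi_-$ and $|e^a-e^b|\le|a-b|(e^a+e^b)/2$, we get

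$$
v_k|\partial_ke^{uZ_c}|\le2|u|\,|\partial_kZ_c|\,\mathbb E_ke^{uZ_c}.
$$

By (2.1),

$$
|\mathbb E[Z_ce^{uZ_c}]|\le\frac{2|u|}N\,\mathbb E\Big[e^{uZ_c}\sum_k\|x_k\||g_k^c|\Big]\le C|u|\,\mathbb Ee^{uZ_c}.
$$

Thus $\mathbb Ee^{uZ_c}\le e^{Cu^2}$, and Chernoff's bound applies to each coordinate. ∎

The next lemma localizes (2.1) by a slow weight.

**Lemma C.4.** *Let $\chi$ be slow.*

*(i) Suppose that $a_k$ does not depend on $\sigma_k$, that $\|a\|\le C\sqrt N$, and that $F$ is scalar with $\|\partial F\|\le C$. Then*

$$
\mathbb E\Big[\chi F\frac{\langle a,e\rangle}{\sqrt N}\Big]=\mathbb E\Big[\frac\chi{\sqrt N}\sum_kv_ka_k\partial_kF\Big]+O\Big(\frac{1+\mathbb E|F|}{\sqrt N}\Big).
$$

*(ii) Suppose that $G$ is regular, that $\|M(\sigma)\|_{\rm op}\le C$, and that column $k$ of $M$ does not depend on $\sigma_k$. Then*

$$
\mathbb E\Big[\frac\chi N\sum_{i,k}v_kM_{ik}\partial_kG_i\Big]=\mathbb E\Big[\chi\frac{\langle G,Me\rangle}N\Big]+O(N^{-1}).
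$$

*Proof.* Apply (2.1) and (B.1). In (i), the error is $N^{-1/2}\sum_k\mathbb E[v_ka_kF(\sigma^k)\partial_k\chi]$, and $|F(\sigma^k)|\le|F|+C$. In (ii), it is $N^{-1}\sum_k\mathbb E[v_ky_k\partial_k\chi]$ up to sign, where

$$
y_k=(M^\top G)_k-2\sigma_k\sum_iM_{ik}\partial_kG_i,\qquad\|y\|\le C\sqrt N .
$$

Cauchy–Schwarz proves both bounds. ∎

## Appendix D. Proofs of Main Results in Section 4.2

**Proof of Proposition 4.2.** Fix a unit vector $c$. By Lemma E.3, it suffices to find $\kappa>0$ with $\mathbb P(\|\partial g^c\|_F^2<\kappa N)=O(N^{-1})$.

Put $\omega=\psi_c'''$. This real analytic function is not identically zero, since otherwise $\tanh(\beta y+h)$ would be a rational function of $y$. Define

$$
\mathcal R=\{j:\|J_j\|^2\ge\delta/8\},\qquad q=\frac1N\sum_{j\in\mathcal R}\omega(m_j)^2 .
$$

The function $q$ is slow.

*Step 1: $q$ is bounded below.* Choose $R$ with $K^4/R^2\le\delta/8$. Let $\mathcal Z$ be the finite set of zeros of $\omega$ in $[-R,R]$, and let $v_*=\min_{|y|\le R}\operatorname{sech}^2(\beta y+h)$.

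For small $r>0$, there is a smooth nondecreasing $\zeta$ with compactly supported derivative such that

$$
0\le\zeta\le v_*\delta/(8K),\qquad\zeta'=1\ \text{ within distance }2r\text{ of }\mathcal Z .
$$

Let $\omega_*>0$ be a lower bound for $\omega^2$ on $\{|y|\le R,\ \operatorname{dist}(y,\mathcal Z)\ge r\}$, and put $\eta_1=\omega_*\delta/(16K^2)$.

Suppose $q\le2\eta_1$. Every row and column of $J$ has squared norm at most $K^2$, and $\|m\|^2\le K^2N$. Each of the following sets therefore carries at most $\delta N/8$ of $\|J\|_F^2$:

- the rows outside $\mathcal R$;
- the rows $j$ with $|m_j|>R$;
- the columns $k$ with $|m_k|>R$;
- the rows $j\in\mathcal R$ with $|m_j|\le R$ and $\operatorname{dist}(m_j,\mathcal Z)\ge r$.

The remaining entries carry at least $\delta N/2$. For these entries $v_k\ge v_*$, and $\partial_k\zeta(m_j)=J_{jk}$ once $2\varepsilon_N\le r$. For all entries, $J_{jk}\partial_k\zeta(m_j)\ge0$ by monotonicity. Using also $\|e\|\le2\sqrt N$, we obtain

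$$
\frac1N\sum_{j,k}v_kJ_{jk}\partial_k\zeta(m_j)\ge\frac{v_*\delta}2,
\qquad
\frac{|\langle\zeta(m),Je\rangle|}N\le\frac{v_*\delta}4 .
$$

Let $\chi$ be a Lipschitz function of $q$ with $1\{q\le\eta_1\}\le\chi\le1\{q\le2\eta_1\}$. Lemma C.4(ii), with $G=\zeta(m)$ and $M=J$, gives

$$
\mathbb P(q\le\eta_1)\le\mathbb E\chi=O(N^{-1}). \tag{D.1}
$$

*Step 2: the Hessian is large.* Define the linear map $\mathcal Ly=\operatorname{off}(J\operatorname{diag}(y)J)$ from $\mathbb R^N$ to matrices with the Frobenius inner product. Its norm is at most $K^2$, and direct expansion gives

$$
\mathcal L^*\mathcal L=J^2\circ J^2-(J\circ J)^2=\Delta+E,\qquad\Delta=\operatorname{diag}(\|J_j\|^4).
$$

By incoherence,

$$
\|E\|_F\le\varepsilon_N\|J^2\|_F+\|J\circ J\|_{\rm op}\|J\circ J\|_F\le C\varepsilon_N\sqrt N .
$$

Consider the regular map

$$
F=\mathcal L^*\big(2c_1J-\mathcal L\psi_c''(m)\big),\qquad\partial F=-(\Delta+E)\,\partial\psi_c''(m).
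$$

The matrix $\partial\psi_c''(m)$ has bounded operator norm. By (C.2), it is within $C\varepsilon_N\sqrt N$ of $\operatorname{diag}(\omega(m))J$ in Frobenius norm. Hence

$$
\|\partial F\|_F\ge\Big(\sum_j\|J_j\|^{10}\omega(m_j)^2\Big)^{1/2}-C\varepsilon_N\sqrt N
\ge\big\{(\delta/8)^{5/2}\sqrt q-C\varepsilon_N\big\}\sqrt N .
$$

By (D.1) and Lemma E.1, there is $\eta_2>0$ such that $\|F\|^2\ge\eta_2N$ with probability $1-O(N^{-1})$. On that event, (3.1) and Lemma C.2 give

$$
\|\partial g^c\|_F\ge\|2c_1J-\mathcal L\psi_c''(m)\|_F-C\varepsilon_N\sqrt N\ge\big(K^{-2}\sqrt{\eta_2}-C\varepsilon_N\big)\sqrt N .
$$

Since $\varepsilon_N\to0$, the required bound follows. ∎

**Proof of Theorem 4.2.** The rate follows from Theorem 4.1 and Proposition 4.2. The Cramér–Wold device applied to $T_c'$ gives the chi-square limit.

The proof of Theorem 4.1 also shows that $T_c=W+o_{\mathbb P}(1)$ and $\widehat V=A_N^{-1}B_NA_N^{-1}+o_{\mathbb P}(1)$. The eigenvalue claim then follows from Lemmas C.3 and E.2 and Proposition 4.2.

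Apply Proposition 4.1 with $\chi$ any $[0,1]$-valued Lipschitz function of $(A_N,B_N)$. In every joint subsequential limit, $W$ is then standard normal and independent of these matrices. Along the stated subsequence,

$$
\sqrt Nc^\top(\widehat\theta-\theta)=T_c(c^\top\widehat Vc)^{1/2}+o_{\mathbb P}(1)\xrightarrow{d}c^\top V^{1/2}\mathcal G .
$$

Another use of Cramér–Wold finishes the proof. ∎

**Proof of Corollary 4.1.** We use two standard facts (Vershynin, 2018, Sections 2.8 and 4.4). Each holds with probability $1-O(N^{-5})$ for a suitable constant.

- A matrix with dimensions $O(N)$ and independent centered entries of bounded sub-Gaussian norm has operator norm $O(\sqrt N)$. The same is true of its symmetric analogue.
- A sum of $O(N)$ independent centered variables of subexponential norm $O(1/N)$ is $O(\sqrt{\log N/N})$.

The first fact bounds $\|J\|_{\rm op}$ in both models. Sub-Gaussian tails give $\max|J_{ik}|=O(\sqrt{\log N/N})$ outside events of summable probability.

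In the SK model with $\mu=0$, apply the second fact to $(J^2)_{ik}=\sum_jJ_{ij}J_{jk}$. It shows that $J^2$ tends to the identity, uniformly in its entries. Adding $\mu/N$ changes these entries by $O(N^{-1/2})$, since $|(J\mathbf 1)_i|\le\|J\|_{\rm op}\sqrt N$.

In the Hopfield model, condition on rows $i$ and $k$ of $\xi$. The terms $J_{ij}J_{jk}$, $j\notin\{i,k\}$, are then independent with subexponential norm $O(1/N)$. Their mean is $J_{ik}/N$ if $i\ne k$, and $n/N^2$ if $i=k$. Thus $J^2$ tends to $\alpha$ times the identity, uniformly in its entries.

In both models $\|J\|_F^2/N=\operatorname{tr}(J^2)/N$ has a positive limit. A union bound and the Borel–Cantelli lemma verify both assumptions almost surely for large $N$. Neither assumption involves $(\beta,h)$. ∎

## Appendix E. Auxiliary Nondegeneracy Results and Their Proofs

Assumption 4.1 is in force. The first lemma is the reverse Poincaré inequality.

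**Lemma E.1.** *Let $F$ be regular and $\kappa>0$. There is $\eta>0$ such that*

$$
\mathbb P\Big(\frac1N\sum_iv_i\tanh^2F_i<\eta\Big)\le2\,\mathbb P(\|\partial F\|_F^2<\kappa N)+\frac CN .
$$

*Proof.* Let $\mathcal B=\{\|\partial F\|_F^2<\kappa N\}$ and $G=\tanh F$. At most $CN/R^2$ indices have $|F_i|>R$ or $|m_i|>R$, and the rows and columns of $\partial F$ have bounded norm. For large fixed $R$, deleting these rows and columns leaves squared Frobenius norm at least $\kappa N/2$ outside $\mathcal B$.

On the remaining entries, $v_k$ is bounded below and $|\partial_kG_i|\ge\operatorname{sech}^2(R+C)|\partial_kF_i|$. Thus, for some $\kappa'>0$,

$$
\Gamma:=\frac1N\sum_{i,k}v_k(\partial_kG_i)^2\ge\kappa'\quad\text{outside }\mathcal B .
$$

The function $q=\|G\|^2/N$ is slow, and $|\langle G,(\partial G)e\rangle|/N\le C_1\sqrt q$. Choose $\eta_1$ with $C_1\sqrt{2\eta_1}\le\kappa'/2$. Let $\chi$ be a Lipschitz function of $q$ with $1\{q\le\eta_1\}\le\chi\le1\{q\le2\eta_1\}$. Lemma C.4(ii) applies with $M=\partial G$ and gives

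$$
\kappa'\{\mathbb E\chi-\mathbb P(\mathcal B)\}\le\mathbb E[\chi\Gamma]\le\frac{\kappa'}2\mathbb E\chi+\frac CN .
$$

Hence $\mathbb P(q\le\eta_1)\le2\mathbb P(\mathcal B)+C/N$.

Finally, choose $R'$ with $K^2/R'^2\le\eta_1/2$. Because $|G_i|\le1$, the sites with $|m_i|>R'$ contribute at most $\eta_1/2$ to $q$. At all other sites $v_i$ is bounded below. ∎

The next two lemmas use a compactness observation. Let $M_N$ be uniformly bounded random symmetric $p\times p$ matrices. Suppose each unit vector $c$ has an $\eta_c>0$ with $\mathbb P(c^\top M_Nc<\eta_c)=O(r_N)$. The inequality $c^\top M_Nc\ge\eta_c$ persists, with $\eta_c/2$, on a fixed neighborhood of $c$. A finite subcover of the sphere therefore gives an $\eta>0$ with $\mathbb P(\lambda_{\min}(M_N)<\eta)=O(r_N)$.

**Lemma E.2.** *There is $\eta_0>0$ such that $\mathbb P(\lambda_{\min}(A_N)<\eta_0)\le C/N$, uniformly on $\Theta$.*

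*Proof.* If $c_1=0$, then $c^\top A_Nc=N^{-1}\sum_iv_i$. This is bounded below, since at least $3N/4$ sites have $|m_i|\le2K$.

Otherwise take $F=c_1m+c_2\mathbf 1$. Then $\|\partial F\|_F^2\ge c_1^2\delta N$ and $c^\top A_Nc\ge N^{-1}\sum_iv_i\tanh^2F_i$. Apply Lemma E.1 and compactness. ∎

**Lemma E.3.** *Suppose each unit vector $c$ has a $\kappa>0$ with $\mathbb P(\|\partial g^c\|_F^2<\kappa N)=O(N^{-1/2})$. Then $\mathbb P(\lambda_{\min}(B_N)<\eta)=O(N^{-1/2})$ for some $\eta>0$.*

*Proof.* Fix $c$ and define

$$
b=\tanh g^c,\qquad Y=\frac{\langle b,e\rangle}{\sqrt N},\qquad\gamma=\frac1N\sum_kv_kb_kg_k^c\ge0 .
$$

Since $y\tanh y\ge\tanh^2y$, Lemma E.1 gives $\mathbb P(\gamma<\eta_1)=O(N^{-1/2})$ for some $\eta_1>0$.

The maps $b$ and $e$ are regular, so $\|\partial Y\|\le C_1$ by Lemma C.1. In particular, $N^{-1/2}\sum_kv_kb_k\partial_kY\le C_1$. As $b_k$ does not depend on $\sigma_k$, (2.1) also gives $\mathbb EY^2\le C_1$.

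Let $u>0$ be fixed and let $\chi\ge0$ be slow. Apply Lemma C.4(i) with $(a,F)$ equal to $((c^\top x_k)_k,c^\top Z)$, $(b,c^\top Z)$ and $(b,Y)$. This yields

$$
0\le\mathbb E[\chi(c^\top Z-uY)^2]\le\mathbb E[\chi(c^\top B_Nc-2u\gamma+u^2C_1)]+O(N^{-1/2}).
$$

Take $u=\eta_1/C_1$, $\eta_2=\eta_1^2/C_1$ and $\chi=(\eta_2-c^\top B_Nc)_+$. On $\{\gamma\ge\eta_1\}$ we have $-2u\gamma+u^2C_1\le-\eta_2$. Therefore

$$
\mathbb E\big[(\eta_2-c^\top B_Nc)_+^2\big]=O(N^{-1/2}).
$$

Markov's inequality bounds $\mathbb P(c^\top B_Nc<\eta_2/2)$, and compactness completes the proof. ∎

## Appendix F. Proof of the Result in Section 6

**Proof of Theorem 6.1.** For the first part, suppose $J_{ik}\neq0$. There are no triangles, so $J_{ij}J_{jk}=0$ for all $j$. By (3.1) and (C.3), $\partial_kg_i^c=2c_1J_{ik}$, where $c_1=\pm1$. Hence $\|\partial g^c\|_F^2\ge4\delta N$ at every configuration. Lemma E.3 and Theorem 4.1 give the claim.

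For the second part, suppose $s_N\le L$ and put $Y=(U-\mathbb EU)/\sqrt N$. Then $\mathbb E\|Y\|^2\le L$ and $\partial_kY=x_k/\sqrt N$.

Fix $\eta>0$. Let $\tau:\mathbb R\to[0,1]$ be Lipschitz, one on $(-\infty,\eta]$ and zero on $[2\eta,\infty)$. Define $\Pi=\tau(B_N)$ by the spectral calculus. Lipschitz functions of symmetric matrices are Lipschitz in Frobenius norm, so the entries of $\Pi$ and $\Pi^2$ are slow. Applying Lemma C.4(i) entrywise gives

$$
\mathbb E\|\Pi Z\|^2=\mathbb E\operatorname{tr}(\Pi^2B_N)+o(1)\le2p\eta+o(1),
\qquad
\mathbb E[Y^\top\Pi Z]=\mathbb E\operatorname{tr}(\Pi A_N)+o(1),
$$

uniformly over the parameters considered.

The trace $\operatorname{tr}(\Pi A_N)$ is nonnegative. It is at least $\eta_0$ when $\lambda_{\min}(B_N)<\eta$ and $\lambda_{\min}(A_N)\ge\eta_0$. By Cauchy–Schwarz and Lemma E.2,

$$
\mathbb P(\lambda_{\min}(B_N)<\eta)\le\eta_0^{-1}\sqrt{2pL\eta}+o(1).
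$$

In Theorem 4.1, let $N\to\infty$ and then $\eta\to0$. This proves the uniform convergence.

Finally, $\operatorname{Var}(U_j)$ is the derivative of $\mathbb EU_j$ with respect to $\theta_j$, and $|U_j|\le CN$. Integrating gives $\int_\Theta s_N\le C$, so $\{s_N>L\}\cap\Theta$ has Lebesgue measure at most $C/L$. Since $d_N\le1$, we obtain $\limsup_N\int_\Theta d_N\le C/L$ for every $L$. ∎
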